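# Smooth complete intersections are Chow stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth complete intersection of hypersurfaces of degree at least two in projective space, other than a quadric hypersurface, is Chow stable. This holds in every dimension, multidegree and characteristic. Consequently the coarse moduli space of smooth complete intersections is a quasi-projective scheme over $\mathbb Z$, which answers a question of Benoist. We also extend the variation of GIT of Casalaina-Martin, Jensen and Laza to all dimensions, and find exactly which of its linearizations make every smooth complete intersection stable.

## 1. Introduction

Let $K$ be an algebraically closed field of any characteristic. Throughout,
$$X=\{f_1=\dots=f_c=0\}\subset\mathbb P^N_K$$
is a smooth complete intersection of codimension $c\ge1$ and dimension $n=N-c\ge0$. Its degrees are $2\le d_1\le\dots\le d_c$, and $D=d_1\cdots d_c$. The condition $D\ge3$ excludes only quadric hypersurfaces.

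### Previous results

Smooth hypersurfaces of degree at least three are stable [MFK, Prop. 4.2]. Much less was known in higher codimension.

* For curves, Mumford reduced Chow stability to a bound on degrees of projections [Mu, Thm. 4.12]. Chow stability of $(2,3)$ curves in $\mathbb P^3$ is described completely in [CJL1].
* Li [Li] recently treated Chow stability of polarized K3 surfaces. These occur as complete intersections only in types $(4)$, $(2,3)$ and $(2,2,2)$.
* In general, Benoist proved an inequality for the weights of the equations $f_i$ [Be2, Thm. 3.1]. He explains that it is weaker than what Hilbert stability requires, and that Hilbert stability was known in very few cases [Be2, §4.2]. The criteria in [Sa] and [HZ, Appendix] are likewise necessary conditions for Chow stability.

Donaldson's theorem [Do] concerns high powers of the polarization, and the K-stability theorem of [CDD] concerns general Fano complete intersections. Neither gives Chow stability of every $X$ in its given embedding.

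For $n\ge1$ and $D\ge3$, smooth complete intersections of fixed type have a coarse moduli space $M$. It is a separated algebraic space of finite type over $\mathbb Z$ [Be1]. Benoist asked whether $M$ is a scheme, and whether it is quasi-projective [Be2, §1.2]. He proved both when all the $d_i$ are equal, and when
$$d_1<d_2=\dots=d_c\quad\text{and}\quad (n+2)d_2>d_1\big((c-1)(d_2-d_1)+1\big).\tag{1}$$
Over $\mathbb C$, quasi-projectivity is due to Viehweg [Vi] when the canonical bundle is ample, and to Bakker, Brunebarbe and Tsimerman [BBT, §7] by Hodge theory beyond that case. These methods do not apply in positive or mixed characteristic.

### New results

**Theorem A.** *If $D\ge3$, then $X$ is Chow stable for the action of $\mathrm{SL}_{N+1}$.*

Chow stability implies stability of the $m$-th Hilbert point for $m\gg0$ [Fo], so $X$ is also Hilbert stable. Over $\mathbb C$, it implies that $X$ is projectively equivalent to a balanced subvariety [Zh].

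Suppose $c\ge2$ and $d_1<d_2$. Then $X$ determines a point $([f_1],[R_X])$ in a product of two projective spaces, where $R_X$ is the Chow form. For rational $\lambda>0$, consider the linearization
$$\mathcal L_\lambda=\mathcal O(\lambda/d_1,\;1/D).$$

**Theorem B.** *Let $n\ge1$, $c\ge2$ and $d_1<d_2$. All smooth complete intersections of this type are $\mathcal L_\lambda$-stable if and only if $\lambda<n+1$.*

**Theorem C.** *For every $n\ge1$ and every multidegree with $D\ge3$, the space $M$ is a quasi-projective scheme over $\mathbb Z$.*

### Method

When $d_1<d_2=\dots=d_c$, the equations are parametrized by a Grassmann bundle over the space of forms $[f_1]$. Its linearizations are $\eta+t\xi$, where $\eta$ comes from the base and $\xi$ is the relative Plücker class. Benoist showed that if the inequality in (1) fails, no ample linearization makes all smooth members stable.

The key idea of Casalaina-Martin, Jensen and Laza [CJL2], for $(2,3)$ curves, is to leave the ample cone. They interpolate between $\eta$ and the Chow polarization on a model where both are semiample, and use linearity of the Hilbert–Mumford index. We follow this idea in Theorem B. The Chow form has degree $D/d_i$ in $f_i$, so $\mathcal L_\lambda$ has slope $t=d_1/((1+\lambda)d_2)$. Theorems A and B therefore give the range
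$$\frac{d_1}{(n+2)d_2}<t\le\frac{d_1}{d_2}.$$
For canonical curves of genus four, this is the range $2/9<t\le2/3$ of [CJL2].

For Theorem A, the difficulty is to bound the Chow weight without classifying degenerations. We combine two lower bounds. One comes from linear sections and allows induction on $n$. The other comes from successive projections. The main new ingredient is Proposition 4, which bounds the degree of every linear projection of $X$ by a coin-tossing probability.

## 2. Chow weights

Fix coordinates $z_0,\dots,z_N$ and real weights $w_0\le\dots\le w_N$. Put
$$L_k=\{z_{k+1}=\dots=z_N=0\},\qquad L_{-1}=\emptyset.$$

An effective $r$-cycle $Z$ has a Chow form $R_Z(u_0,\dots,u_r)$. It is homogeneous of degree $\deg Z$ in each linear form $u_i=\sum_ju_{ij}z_j$. Give $u_{ij}$ weight $w_j$, and let $e_w(Z)$ be the **largest** weight of a monomial of $R_Z$. The function $e_w$ is additive on cycles. Adding a constant $t$ to all weights adds $t(r+1)\deg Z$ to $e_w(Z)$.

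By the Hilbert–Mumford criterion, $Z$ is Chow stable if $e_w(Z)>0$ for all coordinates and all $w\ne0$ with $\sum w_j=0$.

Let $\pi_a$ be the projection $(z_a:\dots:z_N)$ from $L_{a-1}$. For integral $Z$, define $\pi_{a*}Z$ to be $\deg(\pi_a|_Z)\,\overline{\pi_a(Z)}$ if $\pi_a|_Z$ is generically defined and generically finite, and $0$ otherwise. Extend this additively.

The following estimates are standard in spirit; compare [Mu] and [KSZ].

**Lemma 1.** *Let $Z$ be an effective $r$-cycle.*

(a) *If $\ell\in\langle z_j,\dots,z_N\rangle$ vanishes on no component of $Z$, then*
$$e_w(Z)\ge w_j\deg Z+e_w(Z\cdot\{\ell=0\}).$$
*The last term is zero when $r=0$.*

(b) *We have $e_w(Z)\ge(w_0+\dots+w_r)\deg Z$.*

(c) *Regard $\pi_{1*}Z$ as a cycle in $\{z_0=0\}$. Then $\deg\pi_{1*}Z\le\deg Z$, and*
$$e_w(Z)\ge e_w(\pi_{1*}Z)+(\deg Z-\deg\pi_{1*}Z)(w_0+\dots+w_r).$$

*Proof.* We may assume $Z$ is integral.

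(a) The nonzero polynomial $R_Z(\ell,u_1,\dots,u_r)$ is the Chow form of the intersection cycle. Each of its monomials comes from a monomial of $R_Z$ whose $u_0$-part has weight at least $w_j\deg Z$.

(b) Since $Z\not\subset L_{r-1}$, some $z_j$ with $j\ge r$ is nonzero on $Z$. Apply (a) and induct on $r$.

(c) Let $\rho_t(z)=(tz_0:z_1:\dots:z_N)$. Let $\mathcal Z\subset\mathbb P^N\times\mathbb A^1$ be the closure of the family $\rho_t(Z)$, $t\neq0$, and let $Z_0$ be the cycle of its special fibre. The Chow form of $Z_0$ is an initial form of $R_Z$, so $e_w(Z)\ge e_w(Z_0)$.

We claim that $Z_0-\pi_{1*}Z$ is effective. This is clear if $Z=L_0$. Otherwise $(z,t)\mapsto(\rho_t(z),t)$ is a birational morphism $(Z\setminus L_0)\times\mathbb A^1\to\mathcal Z$. The closure of its graph in $Z\times\mathcal Z$ is proper and birational over $\mathcal Z$. On this closure, $\operatorname{div}(t)$ contains the closure of $(Z\setminus L_0)\times\{0\}$ with multiplicity one. Pushing forward proves the claim. Now apply (b) to $Z_0-\pi_{1*}Z$. ∎

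## 3. Linear sections

From now on, put
$$p=\lfloor n/2\rfloor,\qquad h=p+1.$$
The next lemma is a well-known form, for complete intersections, of the theorem on tangencies [Za].

**Lemma 2.** *Let $\Lambda$ be a linear subspace of codimension $j\ge1$. The locus in $X\cap\Lambda$ where the intersection is not transverse has dimension at most $j-1$. Hence*
$$\dim(X\cap\Lambda)\le\max(n-j,\,j-1).$$
*In particular, $\dim(X\cap L)\le p$ for every linear subspace $L$ of dimension at most $c-1$.*

*Proof.* Suppose a hyperplane $\{\ell=0\}$ is tangent to $X$ along an integral projective curve. On that curve $\ell=\sum a_i\,df_i$, where $a_i$ is a section of $\mathcal O(1-d_i)$. These sections all vanish, a contradiction. So each hyperplane is tangent at only finitely many points.

At a non-transverse point, some hyperplane containing $\Lambda$ is tangent to $X$. Such hyperplanes form a $\mathbb P^{j-1}$, which gives the first two claims. For the last, choose $\Lambda\supset L$ of codimension $p+1$. ∎

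**Lemma 3.** *Let $1\le j\le(n+1)/2$ and $w'=(w_j,\dots,w_{N-j})$. Then*
$$e_w(X)\ge D\sum_{i<j}(w_i+w_{N-i})+e_{w'}(X'),$$
*where $X'\subset\mathbb P^{N-2j}$ is a smooth complete intersection of the same multidegree and of dimension $n-2j$. If $2j=n+1$, then $X'$ is empty and the last term is zero.*

*Proof.* By Lemma 2, $X\cap L_{N-j}$ has dimension $n-j$ and is smooth outside a set of dimension at most $j-1$. A general subspace $\Lambda\subset L_{N-j}$ of codimension $j$ misses that set. By Bertini's theorem, $X'=X\cap\Lambda$ is smooth of the expected dimension.

We can write the equations of $\Lambda$ in $L_{N-j}$ as
$$\ell_i=z_i+(\text{a linear form in }z_j,\dots,z_{N-j}),\qquad 0\le i<j.$$
Apply Lemma 1(a) successively to $z_N,\dots,z_{N-j+1},\ell_0,\dots,\ell_{j-1}$.

Finally, $z_j,\dots,z_{N-j}$ are coordinates on $\Lambda$. The Chow form of $X'\subset\Lambda$ is obtained from that of $X'\subset\mathbb P^N$ by setting the other variables to zero. Hence $e_w(X')\ge e_{w'}(X')$. ∎

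## 4. Degrees of projections

Toss a fair coin $c$ times. Let $B$ be the number of heads before the $h$-th tail. If there are fewer than $h$ tails, let $B$ be the total number of heads. Put $A=c-B$.

**Proposition 4.** *Let $L$ be a linear subspace of dimension $k$, with $0\le k\le c-1$. Let $\delta(L)$ be the degree of the cycle obtained by projecting $X$ from $L$. Then*
$$D-\delta(L)\le D\cdot\Pr(B\ge c-k).$$

*Proof.* Put $m=c-k$. Let $W=X\cap L$ as a scheme; we may assume it is nonempty. Write $H$ for the hyperplane class and $E=\bigoplus_i\mathcal O(d_i)$.

**Step 1: transfer from $X$ to $L$.** By [Fu, Prop. 4.4],
$$D-\delta(L)=\int(1+H)^n\cap s(W,X).$$
For an embedding of $W$ in a smooth variety $Y$, the class $c(T_Y)\cap s(W,Y)$ is independent of $Y$ [Fu, Ex. 4.2.6]. Apply this to $Y=X$ and $Y=L$. Since $c(T_X)=(1+H)^{N+1}/c(E)$ and $c(T_L)=(1+H)^{k+1}$, we get
$$D-\delta(L)=\int(1+H)^{-m}c(E)\cap s(W,L).\tag{2}$$
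If $n=0$, then $W$ is finite and reduced, and both sides of (2) count its points.

**Step 2: degenerate the normal cone.** Let $K[x]=K[x_0,\dots,x_k]$ be the coordinate ring of $L$. Let $I$ be the ideal generated by the restrictions $f_i|_L$, some of which may be zero. These generators give a presentation
$$\bigoplus_{a\ge0}I^a/I^{a+1}=K[x,v_1,\dots,v_c]/J.$$
It is bigraded, with $\deg x_i=(1,0)$ and $\deg v_i=(d_i,1)$. For the first grading, its Hilbert series equals that of $K[x]$, namely $(1-t)^{-k-1}$.

Let $J_0$ be the initial ideal of $J$ for a monomial order. Its quotient ring has the same Hilbert series. The top-dimensional components of $V(J_0)$ are therefore coordinate subspaces of dimension $k+1$. Index them by $\alpha$, with multiplicities $\mu_\alpha>0$.

On component $\alpha$, suppose $r_\alpha+1\ge0$ of the $x$-coordinates are free, and let $S_\alpha$ be the set of $i$ with $v_i=0$. Counting dimensions gives $|S_\alpha|=m+r_\alpha$. Comparing leading poles of the Hilbert series at $t=1$ gives
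$$\sum_\alpha\theta_\alpha=1,\qquad\text{where }\ \theta_\alpha=\mu_\alpha\prod_{i\notin S_\alpha}d_i^{-1}.\tag{3}$$
Since $I\subset J$, the ideal $J_0$ contains the initial ideal of $I$. Thus Lemma 2 gives
$$r_\alpha\le\dim W\le p.\tag{4}$$

Sheafify the Gröbner degeneration from $J$ to $J_0$ on $L$. This gives a flat family of cones in $E|_L$, starting from the normal cone $C_WL$. The components of the special cone correspond to the $\alpha$ with $r_\alpha\ge0$. Such a component is the bundle $\bigoplus_{i\notin S_\alpha}\mathcal O(d_i)$ over a linear $\mathbb P^{r_\alpha}$, with multiplicity $\mu_\alpha$.

The projective completions of these cones form a flat family in $\mathbb P(E\oplus1)$, so their cycles are rationally equivalent. Consequently, in the Chow group of $L$,
$$c(E)\cap s(W,L)=\sum_{r_\alpha\ge0}\mu_\alpha\prod_{i\in S_\alpha}(1+d_iH)\cap[\mathbb P^{r_\alpha}].\tag{5}$$

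**Step 3: evaluate.** Suppose $|S|=m+r$. Expanding $1+d_iH=(1+H)+(d_i-1)H$ gives
$$\int_{\mathbb P^r}(1+H)^{-m}\prod_{i\in S}(1+d_iH)=\sum_{Q\subset S,\ |Q|\le r}\ \prod_{i\in Q}(d_i-1).$$
Divide this by $\prod_{i\in S}d_i$ and call the result $P_S$. It is the probability of at least $m$ heads among independent coins indexed by $S$, where coin $i$ shows heads with probability $1/d_i$. By (2) and (5),
$$\frac{D-\delta(L)}D=\sum_{r_\alpha\ge0}\theta_\alpha P_{S_\alpha}.$$

We have $1/d_i\le1/2$, and $|S_\alpha|\le\min(c,m+p)$ by (4). So $P_{S_\alpha}$ is at most the probability of at least $m$ heads in the first $\min(c,m+p)$ fair tosses. That event is exactly $\{B\ge m\}$. Now use (3). ∎

**Corollary 5.** *For any weights $w_0\le\dots\le w_N$,*
$$e_w(X)\ge D\cdot\mathbb E\,[w_A+w_{A+1}+\dots+w_{A+n}].$$

*Proof.* Put $\delta_a=\deg\pi_{a*}X$ for $0\le a\le c$, and $\delta_{c+1}=0$. Put $\omega(a)=w_a+\dots+w_{a+n}$. Apply Lemma 1(c) $c$ times, in successively smaller projective spaces, and then Lemma 1(b). This gives
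$$e_w(X)\ge\sum_{a=0}^c(\delta_a-\delta_{a+1})\,\omega(a)=D\,\omega(0)+\sum_{a=1}^c\delta_a\big(\omega(a)-\omega(a-1)\big).$$
The function $\omega$ is nondecreasing, and Proposition 4 says that $\delta_a\ge D\Pr(A\ge a)$. ∎

For $n=0$, the corollary reads
$$\frac{e_w(X)}D\ge\sum_{b=0}^{c-1}2^{-b-1}w_{c-b}+2^{-c}w_0.\tag{6}$$

## 5. Proof of Theorem A

Fix the multidegree, with $D\ge3$. We show by induction on $n$ that $e_w(X)>0$ for all real $w\ne0$ with $\sum w_i=0$.

### The case $n=0$

If $c=1$, then $X$ consists of $D$ distinct points of $\mathbb P^1$, and $e_w(X)\ge(D-2)w_1>0$.

If $c\ge2$, write the right side of (6) as $\sum P_aw_a$. The $P_a$ are nondecreasing, with $P_0<P_c$. Since $w_0<w_c$,
$$(c+1)\sum_aP_aw_a=\sum_{a<a'}(P_{a'}-P_a)(w_{a'}-w_a)>0.$$

### Setting up the inductive step

Let $n\ge1$, and suppose for a contradiction that $e_w(X)\le0$.

First consider $w=(-1,0,\dots,0,1)$. Since $X$ is smooth, projection from a point lowers its degree by at most one. Since $X$ is irreducible and lies in no hyperplane, $z_N$ does not vanish identically on the projection. Lemma 1 then gives $e_w(X)\ge(D-1)-1>0$. We may therefore assume that
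$$w_1,\dots,w_{N-1}\ \text{ are not all zero.}\tag{7}$$

Define
$$s_i=w_{N-i},\qquad F(a)=-\sum_{i<a}w_i,\qquad G(a)=\sum_{i<a}s_i,\qquad\Delta(a)=F(a)-G(a).$$
The function $F$ is concave, and $G(a)=F(N+1-a)$. For $2j\le N$, we have $\Delta(j)=w_j+\dots+w_{N-j}$.

**The bound from sections.** For $1\le j\le(n+1)/2$, Lemma 3 and the inductive hypothesis give
$$0\ge\frac{e_w(X)}D\ge-\Delta(j)+\frac{n+1-2j}{N+1-2j}\,\Delta(j)=-\frac{c\,\Delta(j)}{N+1-2j}.$$
When $2j\le n$, the middle inequality is strict unless $w_j=\dots=w_{N-j}$. Using (7), we conclude that
$$\Delta(j)\ge0\ \text{ for }0\le j\le\tfrac{n+1}2,\qquad\text{and}\qquad\Delta(1)>0\ \text{ if }n\ge2.\tag{8}$$

**The bound from projections.** Let $T$ be the minimum of $h$ and the number of tails. Then $T=\min(A,h)$. Since $w_A+\dots+w_{A+n}=F(A)-G(B)$, Corollary 5 gives
$$\frac{e_w(X)}D\ge\mathbb E[G(T)-G(B)]+\mathbb E[F(A)-G(T)].\tag{9}$$

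The variables $B$ and $T$ count heads and tails up to a bounded stopping time, so $\mathbb EB=\mathbb ET$. Hence
$$\mathbb E[G(T)-G(B)]=\sum_{j=0}^{c-1}\big(\Pr(T>j)-\Pr(B>j)\big)(s_j-s_p).$$
For $j\le p$, symmetry of the coin shows that $\Pr(T>j)$ is the probability of more than $j$ heads in all. This is at least $\Pr(B>j)$, and also $s_j\ge s_p$. For $j>p$, we have $\Pr(T>j)=0$. Putting $y_b=s_p-s_{p+b}\ge0$, we obtain
$$\mathbb E[G(T)-G(B)]\ge\sum_{b=1}^{c}\Pr(B>p+b)\,y_b\ge0.\tag{10}$$

For the other term of (9), note that $A\le c\le N+1-h$. If $A\ge h$, concavity gives $F(A)\ge\min(F(h),G(h))$. Thus
$$F(A)-G(T)=\Delta(A)\ \text{ if }A\le p,\qquad F(A)-G(T)\ge\min(\Delta(h),0)\ \text{ if }A\ge h.\tag{11}$$

### Case I: $c<h$ or $\Delta(h)\ge0$

By (8) and (11), $F(A)-G(T)\ge0$ always. We show that it is positive for some value of $A$. This suffices, because every value in $\{0,\dots,c\}$ has positive probability.

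If $\Delta(1)>0$, take $A=1$. Otherwise $\Delta(1)=0$ and $n=1$, by (8). Then (7) forces $w_1<0$ and $c\ge2$. Take $A=2$, for which $T=1$ and $F(2)>F(1)=G(1)$.

Now (9) and (10) give $e_w(X)>0$, a contradiction.

### Case II: $c\ge h$ and $\varepsilon:=-\Delta(h)>0$

By (8), $n$ is even. So $n=2p\ge2$ and $c\ge2$. Since $w_h+\dots+w_{N-h}<0$, we have $w_p\le w_h<0$. Inequalities (8)–(11) give
$$\frac{e_w(X)}D\ge\sum_{b=1}^c\Pr(B>p+b)\,y_b+\Pr(A=p)\,\Delta(p)-\Pr(A\ge h)\,\varepsilon.\tag{12}$$

We need a sharper bound from sections. Apply Lemma 3 with $j=p$, and apply (6) to the zero-dimensional scheme $X'$. Every weight in $w'$ is at least $w_p$. So for each integer $0\le m\le c-1$,
$$\Delta(p)\ge\frac{e_{w'}(X')}D\ge\sum_{b=0}^m2^{-b-1}s_{p+b}+2^{-m-1}w_p.$$
Substitute $s_{p+b}=s_p-y_b$ and $s_p=\Delta(p)+\varepsilon-w_p$, and multiply by two. The result is
$$\Psi(m):=\sum_{b=1}^m2^{-b}y_b+2^{-m}\Delta(p)-(2-2^{-m})\varepsilon\ \ge\ -(2-2^{1-m})w_p.\tag{13}$$
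Thus $\Psi(m)>0$ for $m\ge1$. Also $\Psi(0)\ge0$, which says that $\Delta(p)\ge\varepsilon>0$.

Let $\Omega$ be the event $\{B\ge h\}$. On $\Omega$, let $\tau$ be the time of the $h$-th head, and let $m=c-\tau$ be the number of remaining tosses. Put $q=\min(c,2p+1)$. Then $h\le\tau\le q$, and
$$\Pr(\Omega,\ \tau=t)=\binom{t-1}p2^{-t}\qquad(h\le t\le q).$$
We bound the three probabilities in (12).

1. If $\Omega$ occurs and the next $b$ tosses are heads, then $B>p+b$. Hence
$$\Pr(B>p+b)\ge2^{-b}\Pr(\Omega,\ m\ge b).$$

2. Since $q\le2p+1$ and $q\le c$,
$$\mathbb E[2^{-m}\mathbf 1_\Omega]=2^{-c}\binom q{p+1}\le2^{-c}\binom cp=\Pr(A=p).$$
The inequality is strict if $c=h$.

3. The event $A\ge h$ means that at least $h$ tails occur. By symmetry, tails reach $h$ first with probability $\Pr(\Omega)$. Otherwise $\Omega$ occurs and at least one remaining toss is a tail. Hence
$$\Pr(A\ge h)\le\mathbb E[(2-2^{-m})\mathbf 1_\Omega].$$

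Substituting these in (12), and using (13), gives
$$\frac{e_w(X)}D\ge\mathbb E[\Psi(m)\mathbf 1_\Omega]\ge0.$$
If $c=h$, the first inequality is strict, by item 2 and $\Delta(p)>0$. If $c>h$, the second is strict, since $m\ge1$ with positive probability. This contradiction proves Theorem A. ∎

## 6. Proof of Theorem B

For a form $f$, let $\operatorname{wt}_w(f)$ be the **smallest** weight of its monomials, where $z_j$ has weight $w_j$.

**Proposition 6.** *Let $n\ge1$, and let $f$ be any one of the equations $f_i$, of degree $d$. For all weights $w$,*
$$\frac{e_w(X)}D\ge(n+1)\,\frac{\operatorname{wt}_w(f)}d.$$

*Proof.* For $0\le r\le p$, let $k_r$ be the least $k$ with $\dim(X\cap L_k)\ge r$. Then $k_r\le c+r\le N-r$.

The partial derivatives of $f$ have positive degree and no common zero on $X$. So at least $r+1$ of them are not identically zero on $X\cap L_{k_r}$. One of these is $\partial f/\partial z_j$ with $j\le N-r$. Thus $f$ contains a monomial equal to $z_j$ times a monomial in $z_0,\dots,z_{k_r}$. Since $d\ge2$,
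$$\operatorname{wt}_w(f)\le(d-1)w_{k_r}+w_{N-r}\le\frac d2\,(w_{k_r}+w_{N-r}).\tag{14}$$

No $r$-dimensional subvariety of $X$ lies in $L_{k_r-1}$. By Lemma 1(a) and induction, every effective $r$-cycle $Y$ on $X$ with $r\le p$ therefore satisfies
$$e_w(Y)\ge(w_{k_0}+\dots+w_{k_r})\deg Y.\tag{15}$$

Suppose $n=2p+1$. By Lemma 2, the forms $z_N,\dots,z_{N-p}$ cut $X$ properly, leaving a $p$-cycle. Lemma 1(a) and (15) give
$$\frac{e_w(X)}D\ge\sum_{r=0}^p(w_{k_r}+w_{N-r}),$$
and (14) finishes this case.

Suppose $n=2p$. Cut by $z_N,\dots,z_{N-p+1}$. Write the resulting $p$-cycle as $Y_1+Y_2$, where $Y_2$ consists of the components lying in $\{z_{N-p}=0\}$.

The general section $X'\subset\mathbb P^c$ of Lemma 3 consists of $D$ distinct points. At least $\deg Y_2$ of them lie in the hyperplane $z_{N-p}=0$. Proposition 4 for $X'$, with $k=c-1$, gives $\deg Y_2\le D/2$.

Now cut $Y_1$ by $z_{N-p}$, and apply (15) to the result and to $Y_2$. Since $w_{k_p}\le w_{N-p}$, we get
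$$\frac{e_w(X)}D\ge\sum_{r<p}(w_{k_r}+w_{N-r})+\frac12(w_{k_p}+w_{N-p}).$$
Again (14) finishes the proof. ∎

*Proof of Theorem B.* For $w\neq0$ of sum zero, the Hilbert–Mumford index of $([f_1],[R_X])$ is
$$\mu_\lambda(w)=\frac{e_w(X)}D-\lambda\,\frac{\operatorname{wt}_w(f_1)}{d_1}.$$
If $\lambda<n+1$, Proposition 6 and Theorem A give
$$\mu_\lambda(w)\ge\Big(1-\frac\lambda{n+1}\Big)\frac{e_w(X)}D>0.$$

Conversely, let $f_1$ define a smooth hypersurface in the $n+2$ variables $z_{c-1},\dots,z_N$. In $\mathbb P^N$ it defines a cone with vertex $L_{c-2}$. General $f_2,\dots,f_c$ have no common zero on the vertex, so $X$ is smooth by Bertini's theorem.

Give the first $c-1$ coordinates weight $-(n+2)$, and the others weight $c-1$. Then $\operatorname{wt}_w(f_1)/d_1=c-1$ and $e_w(X)/D\le(n+1)(c-1)$. Hence
$$\mu_\lambda(w)\le(n+1-\lambda)(c-1),$$
so this $X$ is not stable when $\lambda\ge n+1$. ∎

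## 7. Proof of Theorem C

Let $\mathcal H$ be the open subscheme of the Hilbert scheme of $\mathbb P^N_{\mathbb Z}$ parametrizing smooth complete intersections of the given type. The action of $\mathrm{PGL}_{N+1}$ on $\mathcal H$ is proper [Be1, Thm. 1.7], and $M$ is the coarse space of the quotient stack.

Taking Chow forms defines an equivariant morphism $\mathcal H\to\mathbf P$ to a projective space over $\mathbb Z$ [MFK, §5.4]. It is injective on geometric points, because a reduced equidimensional subscheme is determined by its cycle. By Theorem A, its image lies in the stable locus.

By Seshadri [Se, Thm. 4], the semistable locus $\mathbf P^{ss}$ has a quotient $Q$ by $\mathrm{SL}_{N+1}$, and $Q$ is projective over $\mathbb Z$. Two geometric points have the same image in $Q$ exactly when their orbit closures meet in the semistable locus.

The invariant morphism $\mathcal H\to Q$ factors through a morphism $M\to Q$. Stable orbits are closed in the semistable locus, so $M\to Q$ is injective on geometric points. It is therefore quasi-finite, and it is separated because $M$ is.

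By Zariski's Main Theorem for algebraic spaces, a separated quasi-finite morphism of finite type is quasi-affine [Kn, II.6.15]. Hence $M$ is a scheme, and the pullback of an ample line bundle on $Q$ is ample on $M$. Thus $M$ is quasi-projective over $\mathbb Z$. ∎
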